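\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{Ramanujan complexes and optimal strong approximation over function fields}
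\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong approximation with the optimal exponent for the reduced norm of the division algebra of degree $d$ that underlies the Ramanujan complexes of Lubotzky, Samuels and Vishne. If $q$ is large in terms of $d$ and $\varepsilon$, the elements of norm $f$ equidistribute modulo a squarefree $g\in\FF_q[t]$ as soon as $\deg f\geq(2d+\varepsilon)\deg g$. The exponent $2d$ cannot be lowered. Consequently the directed diameter of these complexes is $\frac{2d}{d+1}+O_d(1/\log q)$ times the counting lower bound, in every dimension and characteristic. The Ramanujan bound gives the factor $2$. For $d=2$ our factor is the $\frac43$ conjectured by Sardari and Zargar for Morgenstern's graphs.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A connected $(q+1)$-regular graph $X$ is \emph{Ramanujan} if its eigenvalues other than $\pm(q+1)$ have absolute value at most $2\sqrt q$. Its diameter then lies between $\log_q|X|$ and $2\log_q|X|$, up to additive constants \cite{LPS}. For the arithmetic examples the true constant is expected to be $\frac43$. Sardari \cite{Sar} proved this lower bound for families of Lubotzky--Phillips--Sarnak graphs. Sardari and Zargar \cite{SZ} did the same for Morgenstern's graphs \cite{Mor}. They conjectured the matching upper bound, together with an optimal strong approximation theorem for quaternary quadratic forms over $\FF_q[t]$. In Morgenstern's case they derived both from a twisted Linnik--Selberg conjecture.

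Morgenstern's graphs are the first case of a construction in every rank, due to Cartwright and Steger \cite{CS} and to Lubotzky, Samuels and Vishne \cite{LSV2}. Fix $d\geq2$, a prime power $q$ and a generator $\sigma$ of $\mathrm{Gal}(\FF_{q^d}/\FF_q)$. Let
\[
R=\FF_{q^d}[\tau],\qquad \tau\xi=\sigma(\xi)\tau,\qquad t=\tau^d.
\]
This is a maximal $\FF_q[t]$-order in a division algebra $D$ of degree $d$ over $\FF_q(t)$. We write $\det$ and $\tr$ for the reduced norm and trace. If $g\in\FF_q[t]$ is prime to $t$, then $R/g\cong M_d(\FF_q[t]/g)$. The elements of
\[
S=\{1-\xi\tau:\ \xi\in\FF_{q^d}\text{ has norm }1\text{ over }\FF_q\}
\]
have reduced norm $1-t$. For $g$ prime to $t(1-t)$, let $X_d^{q,g}$ be the directed Cayley graph of the subgroup of $\PGL_2$-type quotient $(R/g)^\times/(\FF_q[t]/g)^\times=\PGL_d(\FF_q[t]/g)$ generated by $S$. It consists of the vertices and the edges of colour one of a Ramanujan complex of dimension $d-1$ \cite{LSV2}. When $d=2$, the substitution $t\mapsto1-t$ turns it into Morgenstern's graph, and for odd $q$ it turns $\det$ into the quadratic form studied in \cite{SZ}.

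For irreducible $g$, counting shows that the diameter of $X_d^{q,g}$ is at least $(d+1)\deg g-O_d(1)$. The Ramanujan bound shows that it is at most $(2d+2+o(1))\deg g$. We determine where it lies.

\begin{theorem}\label{thm:diam}
For each $d\geq2$ there are constants $q_0$ and $C$ such that, for every prime power $q\geq q_0$ and every irreducible $g$ prime to $t(1-t)$,
\[
2d\deg g\ \leq\ \diam X_d^{q,g}\ \leq\ \Big(2d+\frac{C}{\log q}\Big)\deg g+C.
\]
The upper bound holds for all squarefree $g$ prime to $t(1-t)$.
\end{theorem}

Lubetzky, Lubotzky and Parzanchevski \cite{LLP} attach to the complex its geodesic flow $Y_d^{q,g}$. The vertices of this digraph are the edges of $X_d^{q,g}$. An edge labelled $s$ points to a following edge labelled $s'$ when $ss'$ has rank $d-1$ modulo $1-t$. For $d=2$ this is the non-backtracking walk. They prove that $Y_d^{q,g}$ is a Ramanujan digraph of degree $q^{d-1}$, with diameter at most $(2+o(1))\log_{q^{d-1}}|Y_d^{q,g}|$.

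\begin{corollary}\label{cor:flow}
For $q\geq q_0(d)$ and irreducible $g$ prime to $t(1-t)$,
\[
\diam Y_d^{q,g}=\Big(\frac{2d}{d+1}+O_d\Big(\frac1{\log q}\Big)\Big)\log_{q^{d-1}}|Y_d^{q,g}|+O_d(1).
\]
\end{corollary}

The upper bounds come from a strong approximation theorem for $\det$, which is an anisotropic form of degree $d$ in $d^2$ variables. For $f\in\FF_q[t]$ with $f(0)=1$ and $\lambda\in R/g$, let $r_f(\lambda)$ be the number of solutions of
\begin{equation}\label{eq:system}
\det x=f,\qquad x\equiv\lambda\bmod g,\qquad x\in1+\tau R.
\end{equation}
Let $\nu(f)$ be the number of solutions without the congruence modulo $g$. The expected value of $r_f(\lambda)$ is $\overline r_f=\nu(f)/|\SL_d(\FF_q[t]/g)|$.

\begin{theorem}\label{thm:main}
For each $d\geq2$ there is a constant $C$ with the following property. Let $q$ be any prime power, let $g$ be squarefree of degree $m\geq1$, and let $f$ have degree $n\geq2dm$, with $f(0)=1$ and $(tf,g)=1$. Then every $\lambda\in R/g$ with $\det\lambda\equiv f\bmod g$ satisfies
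\[
\Big|\frac{r_f(\lambda)}{\overline r_f}-1\Big|\leq C^n\,q^{\,C-\frac{d-1}{4d}(n-2dm)}.
\]
\end{theorem}

For fixed $q\geq q_0(d,\varepsilon)$ this is an asymptotic formula with a power saving in the whole range $n\geq(2d+\varepsilon)m$. In Section~\ref{sec:lower} we show that \eqref{eq:system} can be insoluble when $n=2dm-d$.

The exponent $2d$ has a precedent in the split case. Kamber and Varj\'u \cite{KV}, extending an argument of Sarnak, found the same ratio $\frac{2d}{d+1}$ for lifts from $\SL_d(\mathbb Z/N\mathbb Z)$ to $\SL_d(\mathbb Z)$. Their upper bound solves a linear equation for the last row of the matrix, a step with no counterpart in a division algebra. Our lower bound, like theirs and those of \cite{Sar,SZ}, rests on a congruence for the trace modulo $g^2$.

We now outline the proof of Theorem~\ref{thm:main}. The solutions of \eqref{eq:system} form a variety $V_\lambda$. We use vanishing cycles to show that its cohomology in high degrees is locally constant in $\lambda$, and a bound for Betti numbers to control the other degrees. This strategy goes back to Hooley and Katz \cite{Hoo}, and was developed over $\FF_q[t]$ by Sawin and by Sawin and Shusterman \cite{Saw1,SS}. The obstructions to moving $\lambda$ are pairs of intertwined Higgs fields; for a related use of Higgs fields see \cite{Saw2}.

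The main task is to bound the obstructed locus for every $\lambda$, with no loss at the threshold $n=2dm$. Let $Z$ be a stratum at infinity on which the obstruction space has dimension $h$. Deforming $\lambda$ bounds $\dim Z-h$ (Section~\ref{sec:sym}). Counting the Higgs fields first bounds $\dim Z+h$ (Section~\ref{sec:obs}). Each bound contains a term that measures how degenerate $Z$ is, and these terms cancel when the bounds are added.

\begin{remark}
For $d=2$ we obtain Conjecture~1.1 of \cite{SZ}, and Conjecture~1.2 for Morgenstern's form with $g$ squarefree and $f$ prime to the discriminant, once $q$ is large in terms of $\varepsilon$. We prove neither conjecture for small $q$, and we do not prove the twisted Linnik--Selberg conjecture. For $d\geq3$ our lower bound concerns directed paths. We do not determine the diameter of the undirected $1$-skeleton.
\end{remark}

\section{Lower bound on the diameter}\label{sec:lower}

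We first translate paths into solutions of \eqref{eq:system}. All one-sided ideals of $R$ are principal, $R^\times=\FF_{q^d}^\times$, and $\deg\det x$ equals the degree $\deg_\tau x$ of $x$ in $\tau$.

\begin{lemma}\label{lem:words}
The products of $n$ elements of $S$ are exactly the $x\in1+\tau R$ with $\det x=(1-t)^n$.
\end{lemma}
\begin{proof}
One inclusion is clear. Let $x$ be as stated, with $n>0$. The module $R/Rx$ is nonzero and is killed by $(1-t)^n$. It therefore has a simple quotient that is a module over $R/(1-t)\cong M_d(\FF_q)$, of dimension $d$. Hence $x=x's$ with $s=1-\xi\tau$. Since $\det s$ divides $(1-t)^n$, we have $s\in S$. Now apply induction to $x'$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:diam}]
Put $m=\deg g$ and assume $q>d^3$. Let $\omega\in\FF_{q^d}$ have norm $1$. It is a vertex of $X_d^{q,g}$, by Theorem~\ref{thm:main} with $f=(1-t)^{dj}$, $\lambda=(1-t)^j\omega$ and $j$ large. (The proof of that theorem does not use this section.)

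Suppose that there is a path of length less than $2dm$ from $1$ to $\omega$. After multiplying by a power of $1-t$, we get $x\in1+\tau R$ and $\alpha\in\FF_q[t]$ of degree less than $m$ such that
\[
\det x=(1-t)^n,\qquad 2dm-d\leq n<2dm,\qquad \omega^{-1}x=\alpha+gy\quad(y\in R).
\]
Then
\[
(1-t)^n\equiv\alpha^d+\alpha^{d-1}g\tr y\bmod g^2,\qquad \tr(\omega^{-1}x)=d\alpha+g\tr y.
\]
So $(n,\alpha)$ determines $\tr(\omega^{-1}x)$ modulo $g^2$. This trace has degree at most $n/d<2m$, so it is determined exactly. Its value at $t=0$ is the trace of $\omega^{-1}$ over $\FF_q$.

Since $g$ is irreducible, there are at most $d^2$ pairs $(n,\alpha)$. On the other hand, there are at least $q^{d-1}$ elements of norm $1$, and at most $dq^{d-2}$ of them have a given trace. Their traces thus take at least $q/d>d^2$ values. Hence some $\omega$ is at distance at least $2dm$ from $1$.
\end{proof}

\section{Recollections on Hecke operators and polynomial matrices}\label{sec:recall}

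\subsection{The Ramanujan bound}
The elements counted by $\nu(f)$ correspond to the right ideals of $R$ of norm $f$. Hence
\begin{equation}\label{eq:nu}
\nu(f)=\prod_{\varpi^j\|f}h_j(1,|\varpi|,\dots,|\varpi|^{d-1})\geq q^{(d-1)n},
\end{equation}
where $h_j$ is the complete symmetric polynomial and $|\varpi|=q^{\deg\varpi}$.

\begin{proposition}\label{prop:ram}
Let $f(0)=1$, $\deg f=n$ and $(tf,g)=1$. Then
\[
\sum_{\det\lambda\equiv f}|r_f(\lambda)-\overline r_f|^2\leq d^{2n}q^{(d-1)n}.
\]
\end{proposition}
\begin{proof}
This is the automorphic input of \cite{LSV1,LSV2}. The completion $D_\infty$ is a division algebra \cite[Proposition~3.1]{LSV2}. Let $U$ be the principal congruence subgroup of level $\tau g$ in $\widehat R^\times$. Since ideals are principal,
\[
D^\times\backslash D^\times_{\Aff}/D_\infty^\times U=\FF_{q^d}^\times\backslash(R/\tau g)^\times=(R/g)^\times.
\]
The Hecke operator of norm $f$ acts by $T_fF(\lambda)=\sum_xF(x^{-1}\lambda)$, the sum being over $x\in1+\tau R$ of norm $f$.

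An automorphic representation that is trivial on $D_\infty^\times$ transfers to a discrete representation of $\GL_d$, with the same components at the split places \cite{BR}. At $\infty$ the transfer has the cuspidal support of the trivial representation. By the classification of the discrete spectrum \cite{MW}, it is therefore cuspidal or one-dimensional. In the first case it is tempered \cite{Laf}, and the eigenvalue of $T_f$ has absolute value at most $d^nq^{(d-1)n/2}$. The second case gives functions of $\det\lambda$. It remains to apply $T_f$ to the indicator function of $1$ minus its average over the fibres of $\det$.
\end{proof}

\subsection{Notation}
From now on $O(1)$ depends only on $d$. Put $k=\overline\FF_q$ and $K=k(t)$. We identify $R_k=R\otimes k$ with the ring of matrices in $M_d(k[t])$ that are upper triangular modulo $t$. The algebra $\FF_{q^d}\otimes k$ becomes the algebra $\mathfrak t$ of constant diagonal matrices. The element $\tau$ has ones just above the diagonal and $t$ in the lower left corner. Let $\mathrm M(e)$ be the space of $d\times d$ matrices with polynomial entries of degree at most $e$. The rank of such a matrix means its rank over $K$.

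Until Section~\ref{sec:final} we work over $k$. We fix a squarefree $g\in k[t]$ of degree $m$ with $g(0)\neq0$, and the letter $a$ runs over its roots. We fix $n\geq2dm$ and put
\[
e=\lceil n/d\rceil-m\geq m,\qquad N=(d^2-1)m,\qquad \delta=d(d-1)e-(d-1)m.
\]
Thus $\delta=(d-1)n-N+O(1)$ is essentially the expected dimension of \eqref{eq:system}. Let
\[
W=\{x\in k+\tau R_k:\deg_\tau x\leq n\}\subset\mathrm M(e+m),
\]
and let $z(x)\in k$ be the constant term of $x\in W$. Let $G$ be a fibre of $\det$ on $\GL_d(k[t]/g)$. It is smooth and irreducible of dimension $N$.

If $y\in\mathrm M(e)$ has rank $d-1$, the entries of its adjugate $\adj y$ are sections of $\cO((d-1)e)$ on $\PP^1$. We call their divisor of common zeros the \emph{divisor of $y$}, and write $\Delta$ for its degree. We also write
\[
r_a=\operatorname{rank}y(a),\qquad \Delta_0=\sum_a(d-1-r_a).
\]
The divisor of $y$ contains $\sum_a(d-1-r_a)[a]$. For given $\Delta$ and $(r_a)$, it therefore varies in a family of dimension $\Delta-\Delta_0$.

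\subsection{Dimension counts}
We use two elementary facts repeatedly.

First, let $\mathcal Y$ be a closed subvariety of dimension $s$ of an affine space over $K$. Its closure over $k[t]$ is flat. So the values of its polynomial points at a given element of $k$ lie in a variety of dimension at most $s$, and its points of degree at most $e$ form a variety of dimension at most $s(e+1)$.

Second, an affine $k$-variety has the same dimension as its \emph{cone at infinity}, which is cut out by the top-degree parts of the polynomials vanishing on it.

\begin{lemma}\label{lem:sing}
The matrices of rank $\rho$ in $\mathrm M(e)$ have dimension at most $\rho de+O(1)$. Those of rank $d-1$ with given $\Delta$ and $(r_a)$ have dimension at most $d(d-1)e-\Delta-\Delta_0+O(1)$.
\end{lemma}
\begin{proof}
Let $Q$ be the image of $y:\cO^d\to\cO(e)^d$. It is globally generated, of degree $\beta$ say. Let its saturation $\overline Q$ have degree $\beta+\Delta$. The subbundle $\overline Q$ is a map to a Grassmannian and depends on $d(\rho e-\beta-\Delta)+O(1)$ parameters. The divisor of $\overline Q/Q$ depends on $\Delta$ parameters, or on $\Delta-\Delta_0$ in the second statement. Given these, $Q$ depends on at most $(\rho-1)\Delta$ parameters, by Hermite normal form. Finally, the map $\cO^d\to Q$ depends on $d\beta+O(1)$ parameters. Adding gives both bounds.
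\end{proof}

For a $d\times d$ matrix $\ph$ over a field, let $c(\ph)$ be the dimension of its centralizer, and put $o(\ph)=(d^2-c(\ph))/2$. The next lemma is a form of the isotropy of the global nilpotent cone \cite{Lau,Gin}. We give a proof that is valid in every characteristic.

\begin{lemma}\label{lem:lag}
The matrices $\ph\in\mathrm M(m)$ with a given characteristic polynomial and with $o(\ph(a))\leq o_a$ for all $a$ have dimension at most $\sum_ao_a+O(1)$.
\end{lemma}
\begin{proof}
Passing to the cone at infinity, we may assume that $\ph$ is nilpotent. In this proof, let $a$ run over the roots of a squarefree multiple $\tilde g$ of $g$ of degree $m+2$. The kernels of the powers of $\ph$ form a flag of subbundles $E_\bullet$. The kernels of the powers of $\ph(a)$ form a flag $F_a$, in a flag variety $\mathrm{Fl}_a$ of dimension $o(\ph(a))$. Restrict to a smooth stratum on which these flags vary algebraically and each pair $(E_\bullet(a),F_a)$ has constant relative position. The map $\ph\mapsto(F_a,\ph(a))_a$ is an immersion into $\prod_aT^*\mathrm{Fl}_a$.

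Let $\xi$ be the variation of $E_\bullet$ along a tangent vector. It is a section of $\mathcal End(\cO^d)$ modulo the stabilizer of $E_\bullet$. Since $\ph$ strictly lowers $E_\bullet$, the trace $\tr(\ph\xi)$ is a well-defined polynomial of degree at most $m$. As the relative position is constant, a single element of $M_d(k)$ induces the variations of both $E_\bullet(a)$ and $F_a$. The Liouville form $\theta_a$ of $T^*\mathrm{Fl}_a$ therefore takes the value $\tr(\ph\xi)(a)$. By the residue theorem, $\sum_a\theta_a/\tilde g'(a)$ vanishes on the stratum. The differential of this form is symplectic, so the stratum has dimension at most $\sum_a\dim\mathrm{Fl}_a$.
\end{proof}

\section{Deforming the residue class $\lambda$}\label{sec:sym}

For $(x,\lambda)\in W\times G$ define
\[
H(x,\lambda)=\{(\ph,\ph')\in R_k^2:\ \deg_\tau\ph,\deg_\tau\ph'<dm,\ \ \ph'\lambda\equiv\lambda\ph\bmod g,\ \ \ph'x=x\ph\}.
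\]
The elements of $R_k$ of degree less than $dm$ map bijectively onto $R_k/g$, so $\ph$ and $\ph'$ determine each other. Their traces are congruent modulo $g$ and have degree less than $m$, so they are equal. The space $H(x,\lambda)$ contains the scalar polynomials of degree less than $m$, and we put
\[
h=h(x,\lambda)=\dim H(x,\lambda)-m.
\]
We show that $\lambda$ can be moved in $N-h$ directions without changing the local structure of $x$. The algebra $\cA=M_d(k(\!(1/t)\!))$ is the direct sum of the subalgebras $\cA_+=\tau R_k$ and $\cA_-=\mathfrak t[[\tau^{-1}]]\subset M_d(k[[1/t]])$.

\begin{proposition}\label{prop:sym}
Suppose that $x$ has rank at least $d-1$. Let $(\Lambda,\mathfrak m)$ be the complete local ring of $W\times G\times\Aff^{N-h}$ at $(x,\lambda,0)$, with universal point $(\mathbf x,\boldsymbol\lambda,s)$. There are $\gamma_\pm,\gamma'_\pm\in1+\cA_\pm\widehat\otimes\mathfrak m$, equal to $1$ at $s=0$, such that $\det\gamma_\pm=\det\gamma'_\pm$ and
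\[
x^\sharp:=\gamma'_+\mathbf x\gamma_+^{-1}=\gamma'_-\mathbf x\gamma_-^{-1},
\]
and such that the derivative in $s$ of $\lambda^\sharp:=\gamma'_+\boldsymbol\lambda\gamma_+^{-1}\bmod g$ is injective at the closed point.
\end{proposition}

The first expression for $x^\sharp$ shows that it is integral, with the same constant term and determinant as $\mathbf x$. The second shows that its degree is at most $n$. So $(x^\sharp,\lambda^\sharp)$ is a $\Lambda$-point of $W\times G$.

\begin{proof}
The ring $k(\!(1/t)\!)\widehat\otimes\Lambda$ is local, with residue field $k(\!(1/t)\!)$. Over it we can choose bases of the source and target in which $\mathbf x=\mathrm{diag}(1,\dots,1,\eta)$. Consider the pairs of block matrices
\begin{equation}\label{eq:blocks}
\xi=\begin{pmatrix}\alpha&\eta\beta\\ \beta'&\epsilon\end{pmatrix},\qquad
\xi'=\begin{pmatrix}\alpha&\beta\\ \eta\beta'&\epsilon\end{pmatrix}.
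\end{equation}
They satisfy $\xi'\mathbf x=\mathbf x\xi$ and have equal characteristic polynomials. Modulo $\mathfrak m$ they give exactly the space
\[
\mathfrak s=\{(\xi,\xi')\in\cA^2:\ \xi'x=x\xi,\ \tr\xi=\tr\xi'\}.
\]
This space has dimension $d^2$ over $k(\!(1/t)\!)$ and is isotropic for the form $\tr(\xi_1'\xi_2')-\tr(\xi_1\xi_2)$. Hence $\mathfrak s^\perp=\mathfrak s$.

We claim that the matrices
\begin{equation}\label{eq:directions}
\xi'_+\lambda-\lambda\xi_+\bmod g,\qquad(\xi,\xi')\in\mathfrak s,
\end{equation}
span a space of dimension $N-h$. Here the subscript denotes projection to $\cA_+$. Every linear form on $M_d(k[t]/g)$ can be written as
\[
\mu\longmapsto\sum_a\frac{\tr(\ph\lambda^{-1}\mu)(a)}{a\,g'(a)}
\]
for a unique $\ph\in R_k$ with $\deg_\tau\ph<dm$. Let $\ph'\equiv\lambda\ph\lambda^{-1}$ satisfy the same degree bound. By the residue theorem, the value of this form on \eqref{eq:directions} is the coefficient of $t^0$ in $(\tr\ph'\xi'_+-\tr\ph\xi_+)/g$. We may drop the subscripts, because $\ph/g$ and $\ph'/g$ lie in $\tau^{-1}\cA_-$. So the form kills all of \eqref{eq:directions} if and only if $(\ph,\ph')\in\mathfrak s^\perp=\mathfrak s$, that is, $(\ph,\ph')\in H(x,\lambda)$. The span therefore has dimension $d^2m-(h+m)=N-h$.

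Choose $N-h$ elements of $\mathfrak s$ giving a basis of the span, and lift them to pairs $(\xi_i,\xi_i')$ of the form \eqref{eq:blocks}. Put $\xi=\sum s_i\xi_i$ and $\xi'=\sum s_i\xi_i'$. Successive approximation modulo powers of $\mathfrak m$ gives unique factorizations
\[
1+\xi=\gamma_-^{-1}\gamma_+,\qquad 1+\xi'=\gamma_-'^{-1}\gamma'_+.
\]
The two expressions for $x^\sharp$ agree because $(1+\xi')\mathbf x=\mathbf x(1+\xi)$. We have $\det(1+\xi)=\det(1+\xi')$, and the factorization of scalars along $tk[t]\oplus k[[1/t]]$ is also unique. Hence $\det\gamma_\pm=\det\gamma'_\pm$. The derivatives $\partial\lambda^\sharp/\partial s_i$ are the chosen basis vectors.
\end{proof}

\begin{corollary}\label{cor:ula}
Suppose that $G$ is the fibre $\det\lambda\equiv f$, where $f\in k[t]$. Let
\[
Y=\{(x,\lambda)\in W\times G:\ x\equiv z(x)\lambda\bmod g,\ \det x=z(x)^df\},
\]
and let $\mathcal F$ be the extension by zero of $\Ql$ from the open set $z\neq0$ of $Y$. Then $\mathcal F$ is universally locally acyclic over $G$ at every point where $x$ has rank at least $d-1$ and $h=0$.
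\end{corollary}
\begin{proof}
Complete at the given point. The map $(\mathbf x,\boldsymbol\lambda,s)\mapsto(x^\sharp,\lambda^\sharp,s)$ is an automorphism of the completion of $Y\times\Aff^N$. The map $(\mathbf x,\boldsymbol\lambda,s)\mapsto(\mathbf x,\boldsymbol\lambda,\lambda^\sharp)$ is an isomorphism onto the completion of $Y\times G$. Both preserve $z$. So $Y\times\Aff^N$, mapped to $G$ by $\lambda$, is formally isomorphic to $Y\times G$, mapped to $G$ by projection, compatibly with $z$. By Artin approximation \cite[Corollary~2.6]{Art} over $G\times\Aff^1$, the two are \'etale locally isomorphic. A constant family is universally locally acyclic, and this property can be checked after the smooth pullback from $Y$ to $Y\times\Aff^N$.
\end{proof}

The points at infinity of \eqref{eq:system} will lie in the set
\[
B_\lambda=\{y\in\mathrm M(e):\ gy\in W,\ z(gy)=0,\ \det y=0,\ \lambda(a)^{-1}y(a)\text{ is nilpotent for all }a\}.
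\]
A \emph{stratum} is an irreducible locally closed subset of $B_\lambda$ on which $y$ has rank $d-1$ and the numbers $\Delta$, $r_a$ and $h=h(gy,\lambda)$ are constant. Finitely many strata cover the locus of rank $d-1$.

\begin{corollary}\label{cor:minus}
Every stratum $Z$ satisfies $\dim Z-h\leq\delta-\Delta+O(1)$.
\end{corollary}
\begin{proof}
Let $\mathcal T$ be the set of pairs $(y',\lambda')$ with $\lambda'\in G$ and $y'\in B_{\lambda'}$, where $y'$ has rank $d-1$, has the ranks $r_a$ at the roots, and has a divisor of degree at least $\Delta$. For fixed $y'$, the nilpotence of $\lambda'(a)^{-1}y'(a)$ is that of an $r_a\times r_a$ block of $\lambda'(a)^{-1}$ in suitable bases. It has codimension $r_a$. By Lemma~\ref{lem:sing},
\[
\dim\mathcal T\leq d(d-1)e-\Delta-\Delta_0+N-\sum_ar_a+O(1)=\delta-\Delta+N+O(1).
\]

Shrink $Z$ so that it is smooth and the divisor of $y$ varies algebraically. Then $\adj y$ is divisible by a monic polynomial over $\cO(Z)$ of some degree $\Delta'$, and has degree at most $(d-1)e-(\Delta-\Delta')$. Restrict Proposition~\ref{prop:sym} to the completion of $gZ\times\{\lambda\}\times\Aff^{N-h}$ at a point, and put $y^\sharp=x^\sharp/g$. The map $(y^\sharp,\lambda^\sharp)$ is injective on tangent spaces. The Zariski closure of its image thus has dimension at least $\dim Z+N-h$.

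It suffices to see that its generic point lies in $\mathcal T$. Multiplication by $\gamma_+'$ and $\gamma_+^{-1}$ preserves the ranks and the nilpotence. Moreover $\adj y^\sharp=\gamma_\pm(\adj y)\gamma_\pm'^{-1}$. The sign $+$ shows that the divisibility persists, and the sign $-$ shows that the degree bound persists.
\end{proof}

\section{The obstructed locus in $B_\lambda$}\label{sec:obs}

In this section we prove the following estimate, which is uniform in $\lambda$.

\begin{proposition}\label{prop:boundary}
We have $\dim B_\lambda\leq\delta+O(1)$. The set of $y\in B_\lambda$ that have rank at most $d-2$ or have $h(gy,\lambda)>0$ has dimension at most
\[
\delta-\tfrac12(d-1)(e-m)+O(1).
\]
\end{proposition}

It follows from Corollary~\ref{cor:minus} and a companion inequality.

\begin{proposition}\label{prop:plus}
Every stratum $Z$ with $h>0$ satisfies $\dim Z+h\leq(d-1)^2e+\Delta+O(1)$.
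\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
Note that $(d-1)^2e=\delta-(d-1)(e-m)$. By Lemma~\ref{lem:sing}, the matrices of rank at most $d-2$ have dimension at most $(d-1)^2e+O(1)$. For a stratum with $h>0$, add the inequalities of Corollary~\ref{cor:minus} and Proposition~\ref{prop:plus}. For a stratum with $h=0$, use Corollary~\ref{cor:minus} alone.
\end{proof}

\subsection{Counting the Higgs fields first}
Fix a stratum $Z$ with $h>0$. Let $y\in Z$ and $(\ph,\ph')\in H(gy,\lambda)$. By \eqref{eq:blocks}, $\ph$ and $\ph'$ have the same characteristic polynomial $\chi(T)$, and they act on $\ker y$ and $\operatorname{coker}y$ by the same scalar. The coefficient of $T^{d-j}$ in $\chi$ has degree less than $jm$ for $j\geq1$, so this scalar is a polynomial of degree less than $m$. The triples $(y,\ph,\ph')$ for which it is zero therefore form an irreducible variety $P$ of dimension $\dim Z+h$.

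We replace $P$ by a dense open subset on which $\ph\neq0$ and all the discrete invariants used below are constant. Then neither $\ph$ nor $\ph'$ is scalar. From now on, the only size conditions we use are $y\in\mathrm M(e)$ and $\ph,\ph'\in\mathrm M(m)$. Transposition then exchanges the roles of $\ph$ and $\ph'$, so we may assume that $c(\ph)\geq c(\ph')$. Write
\[
c=c(\ph),\qquad o=o(\ph),\qquad c_a=c(\ph(a)),\qquad o_a=o(\ph(a))\leq o,\qquad w_a=\lambda(a)^{-1}y(a).
\]
The matrix $w_a$ is nilpotent of rank $r_a$ and commutes with $\ph(a)$.

Let $\chi_0=T,\chi_1,\chi_2,\dots$ be the distinct monic irreducible factors of $\chi$ over $K$. Let $d_i$ be their degrees, and put $\kappa=\sum d_i$. The polynomials $\chi_i$ depend on $m\big(\sum\binom{d_i}2+\kappa-1\big)+O(1)$ parameters, and their values at the roots of $g$ can be prescribed independently. Every generalized eigenspace of $\ph(a)$ meets $\ker w_a$. So the $\kappa$ roots of $\prod\chi_i$ take at most $d-r_a$ values at $t=a$, a condition of codimension at least $\kappa-d+r_a$. These codimensions sum to $m(\kappa-1)-\Delta_0$. By Lemma~\ref{lem:lag}, the pairs $(\ph,\ph')$ that occur in $P$ have dimension at most
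\begin{equation}\label{eq:base}
m\sum_i\binom{d_i}2+\sum_ao_a+\Delta_0+O(1).
\end{equation}

Now fix $(\ph,\ph')$. The matrix $y$ lies in the $K$-vector space $\cH$ of solutions of $\ph'y=y\ph$, and it respects the primary decompositions. It is singular on the $T$-primary component and invertible on the others. By the Cauchy--Schwarz inequality for the Jordan types, $\dim\cH\leq c$, with equality only if $\ph$ and $\ph'$ are conjugate. So the singular elements of $\cH$ form a $K$-variety of dimension at most $c-1$.

For $i\geq1$, let $\det_i(y)$ be the determinant of $y:\ker\chi_i(\ph)\to\ker\chi_i(\ph')$ over the field $K_i=K[T]/\chi_i$, with respect to fixed bases.

\begin{lemma}\label{lem:fix}
Given $(\ph,\ph')$, the tuple $(\det_i(y))_{i\geq1}$ depends on at most $\Delta-\Delta_0+O(1)$ parameters. The singular elements of $\cH$ with given nonzero values of the $\det_i$ form a $K$-variety of dimension at most $c-\kappa$.
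\end{lemma}
\begin{proof}
Away from a finite set of points that depends only on $\ph$, $\ph'$ and the bases, the primary decompositions and the bases are integral. If $y$ has rank $d-1$ at such a point, its components with $i\geq1$ are invertible there, and $\det_i(y)$ is a unit. Fix the divisor of $y$. Then $\det_i(y)$ is a unit outside a fixed finite set of places of $K_i$, and it lies in a fixed finite-dimensional $k$-space. So it takes finitely many values modulo $k^\times$. This proves the first claim.

For the second, the singularity of the $T$-primary component lowers the bound $c$ by one, as above. The map $\det_i$ is a surjective homomorphism from the automorphism group of the $i$th component to $\mathrm{Res}_{K_i/K}\mathbb G_m$, as one sees on a single cyclic summand. So fixing it lowers the dimension by $d_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:plus}}
We must show that $\dim P\leq(d-1)^2e+\Delta+O(1)$. We omit the terms $O(1)$ throughout the proof.

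\medskip\noindent\emph{Case 1: $\ph$ is not nilpotent and satisfies no equation $\ph^2=b\ph$ with $b\in K$.}
By \eqref{eq:base}, Lemma~\ref{lem:fix} and $m\leq e$,
\[
\dim P\leq e\Big(\sum_i\binom{d_i}2+o+c-\kappa\Big)+\Delta.
\]
It is therefore enough to prove
\begin{equation}\label{eq:comb}
c+\sum_id_i(d_i-1)-2\kappa\leq d^2-4d+2.
\end{equation}
The nonzero numbers $n_{ij}=\dim\ker\chi_i(\ph)^j-\dim\ker\chi_i(\ph)^{j-1}$ form a partition of $d$. We have $d_i\mid n_{ij}$ and $c=\sum n_{ij}^2/d_i$. So the left side of \eqref{eq:comb} is at most $\sum n_{ij}^2-2\kappa$, and $\kappa\geq2$.

If there are at least three parts, this is at most $(d-2)^2+2-4$, as required. If there are two parts, then $d_1\geq2$ by the hypothesis of this case, so $\kappa\geq3$. When both parts are at least $2$, we get at most $(d-2)^2+4-6$, as required. Otherwise $d-1=d_1j$ for some $j$, and \eqref{eq:comb} reduces to the true inequality $(d_1-1)(j^2-1)\geq2(j-1)$.

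\medskip
In the remaining cases all $d_i$ equal $1$, and we attach to $\ph$ a partition $\pi_1\geq\pi_2\geq\cdots$ of $d$. If $\ph$ is nilpotent, then $\pi_j=\dim\ker\ph^j-\dim\ker\ph^{j-1}$. If $\ph^2=b\ph$ with $b\neq0$, the parts are the dimensions of the two eigenspaces. In both situations $o=\sum_{i<j}\pi_i\pi_j$, and each $\ph(a)$ has at least $\pi_1$ Jordan blocks.

\medskip\noindent\emph{Case 2: $\pi$ is not $(d-1,1)$, $(1,1,1)$ or $(2,2)$.}
Evaluate $y$ at $e+1$ points that include the roots of $g$. Each value lies in a variety of dimension at most $c-1\leq(d-1)^2$. At a root, $w_a$ is also a nilpotent element of the centralizer of $\ph(a)$. These elements have codimension equal to the number of Jordan blocks, so their dimension is at most $c_a-\pi_1$. By \eqref{eq:base}, it suffices to show that
\[
o_a+\min(c_a-\pi_1,\,c-1)\leq(d-1)^2.
\]
If $o_a=o$, this follows from $o+\pi_1\geq2d-1$. If $o_a<o$, it follows from $o+(o-o_a)+1\geq2d-1$.

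Both inequalities hold when $o\geq2d-3$ and $\pi_1\geq2$. This covers every $\pi$ except $(1,\dots,1)$ with $d\geq4$ and $(d-2,2)$ with $d\geq5$. For the former, $o\geq2d-2$. For the latter, $o=2d-4$ and $\pi_1\geq3$. Moreover $\ph(a)$ satisfies a quadratic equation, so $o_a<o$ implies $o_a\leq d-1\leq o-2$. So both inequalities hold here too.

\medskip\noindent\emph{Case 3: $\pi=(1,1,1)$.}
Here $d=3$, and $\ph$ and $\ph'$ are regular nilpotent. So $y=y_0(p_1\ph+p_2\ph^2)$, with $y_0\in\cH$ fixed and invertible and $p_1,p_2\in K$. The matrix $\adj y$ is $p_1^2$ times a fixed matrix, so the divisor of $y$ determines $p_1$ up to $k^\times$. Given $p_1$, the matrix $y$ lies on a $K$-line. By \eqref{eq:base}, $\dim P\leq3m+e+\Delta\leq4e+\Delta$.

\medskip\noindent\emph{Case 4: $\pi=(d-1,1)$, and either $\ph$ is not nilpotent or $y\ph=0$.}
If $\ph$ is not nilpotent, let $L$ be an eigenspace of dimension one, and let $L'$ be the primary component of $\ph'$ for the other eigenvalue. Fix $\det_1(y)$. If $\ph$ is nilpotent and $y\ph=0$, put $L=\im\ph=\ker y$ and $L'=\ker\ph'=\im y$. Fix the determinant of $y:K^d/L\to L'$, which the divisor of $y$ determines up to $k^\times$.

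Either way we have used $\Delta-\Delta_0$ parameters. Every point in the cone at infinity of the remaining $y$ kills $L$, has image in $L'$, and has rank at most $d-2$. Deleting a suitable row and column embeds this cone in the singular matrices of size $d-1$ and degree at most $e$. By \eqref{eq:base} and Lemma~\ref{lem:sing},
\[
\dim P\leq(d-1)m+(d-1)(d-2)e+\Delta\leq(d-1)^2e+\Delta.
\]

\medskip\noindent\emph{Case 5: $\ph$ is nilpotent of rank one and $y\ph\neq0$.}
Then $d\geq3$. Write $\ph=b\,uv^T$, where $b\in k[t]$ and $u,v$ are primitive polynomial vectors of degrees $\mu,\nu$ with $v^Tu=0$. Call a root $a$ \emph{active} if $b(a)\neq0$, and let $m_1$ be the number of active roots. Then $\mu+\nu\leq m_1$. The pair $(u,v)$ is a map to the variety of incident points and hyperplanes, and depends on $(d-1)(\mu+\nu)$ parameters. The polynomial $b$ depends on $m_1-\mu-\nu$ parameters. So the dimension of the $\ph$ is at most
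\begin{equation}\label{eq:rankone}
m_1+(d-2)(\mu+\nu)\leq(d-1)m_1.
\end{equation}
At an active root, $w_a$ preserves the line $\im\ph(a)$ and hence kills it. So $y\ph=\ph'y$ vanishes there. Write $\cO^d/u=\bigoplus\cO(\mu_i)$, with $\mu_i\geq0$ and $\sum\mu_i=\mu$. Since $\ph'y$ has rank one, $\ph'$ has rank one or two.

Suppose that $\ph'$ has rank two. The vector $yu$ lies in $\ker\ph'\cap\im\ph'$, of rank at most $\min(2,d-2)$. It has degree at most $e+\mu$ and vanishes at the active roots. So it depends on at most $(d-2)\mu+2(e-m_1)$ parameters. The elements of $\cH\cap\mathrm M(e)$ that kill $u$ are maps $\cO^d/u\to(\ker\ph')(e)$, and these have dimension at most $(d-2)((d-1)e-\mu)$. Therefore
\[
\dim P\leq(d-1)m_1+(d-1)(d-2)e+2(e-m_1)\leq(d-1)^2e.
\]

Suppose that $\ph'=b'u'v'^T$ has rank one, with $u',v'$ primitive. It is nonzero at the same roots as $\ph$, so $\nu':=\deg v'\leq m_1$. Write $v'^\perp=\bigoplus\cO(-\nu_j')$, with $\nu'_j\geq0$ and $\sum\nu'_j=\nu'$. We have $v'^Ty=p\,v^T$ for a nonzero polynomial $p$ that vanishes at the active roots. It depends on
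\begin{equation}\label{eq:p}
e+\nu'-\nu-m_1
\end{equation}
parameters. Fix $p$. Then $y=y_0+\theta$ with $y_0$ fixed and $\theta:\cO^d/u\to v'^\perp(e)$. This $\theta$ is a square matrix of size $d-1$ with $\deg\theta_{ji}\leq e-\mu_i-\nu'_j$.

The map $y$ is nonzero on $u$ and on $K^d/v^\perp$. So the induced map $v^\perp/u\to v'^\perp/u'$ is singular, which imposes one condition on the value of $\theta$ at every point. At an active root this map becomes nilpotent after composing with $\lambda(a)^{-1}$, which imposes $d-2$ conditions.

Take $e+1$ points that include the active roots. Choose pairwise disjoint sets $I_i$ of $\mu_i$ active roots, and pairwise disjoint sets $J_j$ of $\nu_j'$ active roots. The entry $\theta_{ji}$ is determined by its values at the chosen points outside $I_i\cup J_j$. We may thus discard column $i$ at the points of $I_i$ and row $j$ at the points of $J_j$. Discarding a row or a column saves $d-1$ dimensions instead of $d-2$. Discarding both saves $2d-3\geq d$. So $\theta$ depends on at most
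\[
(d-1)^2e-(e-m_1)-(d-2)m_1-\mu-\nu'
\]
parameters. Adding \eqref{eq:p} and the left side of \eqref{eq:rankone} gives
\[
\dim P\leq(d-1)^2e+(d-3)(\mu+\nu-m_1)\leq(d-1)^2e.
\]

\medskip\noindent\emph{Case 6: $\pi=(2,2)$.}
Here $d=4$, the matrix $\ph$ has rank two, and $\ph^2=b\ph$, possibly with $b=0$. The previous cases already prove Proposition~\ref{prop:boundary} for $d=2$, and we use this. Let $g_1$ have as roots those $a$ with $o_a=4$, and put $m_1=\deg g_1$. Then \eqref{eq:base} is at most $3m+m_1+\Delta_0$.

Let the subbundle $L=\ker\ph$ have degree $-\nu$. The two summands of $\cO^4/L$ have degrees between $0$ and $m$, since $\ph$ embeds this bundle in $\cO(m)^4$. As $c(\ph')\leq8$, both $\ker\ph'$ and $\ker(\ph'-b)$ have rank at most two. The elements of $\cH\cap\mathrm M(e)$ that vanish on $L$ are maps $\cO^4/L\to\ker(\ph'-b)(e)$. They have dimension at most $4e-2\nu$.

It remains to count the restrictions $y|_L:L\to\ker\ph'$. Let $A$ be a $4\times2$ matrix of degree at most $\nu$ whose columns are a $k[t]$-basis of $L$. Let $A'$ be a general constant $2\times4$ matrix. Then $y_1=A'yA$ is singular, has degree at most $e+\nu$, and determines $y|_L$. The matrix $\lambda_1=A'\lambda A$ is invertible modulo $g_1$. At a root of $g_1$ we have $L(a)=\ker\ph(a)$, which $w_a$ preserves. So $\lambda_1(a)^{-1}y_1(a)$ is nilpotent there. Thus $ty_1$ lies in the set $B_{\lambda_1}$ for $d=2$, with modulus $g_1$ and with $e+\nu+2$ in place of $e$. That set has dimension at most $2(e+\nu)-m_1$. Altogether
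\[
\dim P\leq3m+6e+\Delta_0\leq9e+\Delta.
\]
This completes the proof of Proposition~\ref{prop:plus}.\qed

\section{Strong approximation and Ramanujan complexes}\label{sec:final}

We return to the setting of Theorem~\ref{thm:main}. Let $V$ be the affine $\FF_q$-scheme of $x\in1+\tau R$ with $\deg_\tau x\leq n$ and $\det x=f$. Let $G$ be the $\FF_q$-variety $\det\lambda\equiv f$ in $R/g$. Let $p:V\to G$ be reduction modulo $g$, with fibres $V_\lambda$. Over $k$, let $\overline V\subset\PP(W)\times G$ be the reduced closure of the graph of $p$. Its boundary is given by $z=0$.

\begin{lemma}\label{lem:infinity}
If $([x],\lambda)\in\overline V$ and $z(x)=0$, then $x=gy$ with $y\in B_\lambda$.
\end{lemma}
\begin{proof}
Lift $\lambda$ to a matrix of degree less than $m$. On the cone over $\overline V$ we can write $x=z\lambda+gy$, and $z$ is not a zero divisor there. Write $\det(T\lambda+y)=\sum_jP_jT^{d-j}$. The equation $\det x=z^df$ reads $\sum_jz^{d-j}g^jP_j=z^df$. For $1\leq i\leq d$, reduce modulo $g^{i+1}$ and divide by $z^{d-i}$:
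\[
\sum_{j\leq i}z^{i-j}g^jP_j\equiv z^if\bmod g^{i+1}.
\]
At $z=0$ this gives $g\mid P_i$. So each $\lambda(a)^{-1}y(a)$ is nilpotent. Also $\det y=0$ when $z=0$.
\end{proof}

\begin{lemma}\label{lem:lisse}
There is a number $w=2\delta-\frac12(d-1)(e-m)+O(1)$, with $w\geq\delta$, such that $R^ip_!\Ql$ is lisse on $G$ for all $i>w$.
\end{lemma}
\begin{proof}
Fix $\lambda\in G(k)$. Let $\Sigma\subset\overline V_\lambda$ be the closed set where $x$ has rank at most $d-2$ or $h(x,\lambda)>0$. Intersecting a projective variety with the hyperplane $z=0$ lowers its dimension by at most one. So Lemma~\ref{lem:infinity} and Proposition~\ref{prop:boundary} give, uniformly in $\lambda$,
\[
\dim\overline V_\lambda\leq\delta_1:=\delta+O(1),\qquad\dim\Sigma\leq\delta_2:=\delta-\tfrac12(d-1)(e-m)+O(1).
\]

Take a smooth curve mapping to $G$ that passes through $\lambda$ and meets the dense open set where all $R^ip_!\Ql$ are lisse. Let $\Phi$ be the complex of vanishing cycles along this curve for the extension by zero of $\Ql$ from $V$ to $\overline V$. By Corollary~\ref{cor:ula}, $\Phi$ is supported on $\Sigma$. Nearby cycles are right exact for the perverse $t$-structure \cite[4.4.2]{BBD}, so the support of the $j$th cohomology sheaf of $\Phi$ has dimension at most $\min(\delta_2,\delta_1-j)$. Hence $H^i(\overline V_\lambda,\Phi)=0$ for $i>\delta_1+\delta_2$.

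By proper base change, the specialization map from the stalk of $R^ip_!\Ql$ at $\lambda$ to its generic stalk is bijective for $i>\delta_1+\delta_2+1$. This holds at every closed point of the smooth variety $G$, so these sheaves are lisse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first let the constant field grow. Let $j\to\infty$ with $j\equiv1\bmod d$. The constants implied by $\ll$ may depend on everything except $j$. The ring $R\otimes\FF_{q^j}$ is a ring of the same kind over $\FF_{q^j}$. So Proposition~\ref{prop:ram} applies to the function
\[
E_j(\lambda)=\#V_\lambda(\FF_{q^j})-\frac{\#V(\FF_{q^j})}{\#G(\FF_{q^j})}
\]
on $G(\FF_{q^j})$. It shows that the mean square of $E_j$ is $\ll q^{j((d-1)n-N)}\leq q^{jw}$.

By Deligne's theorem \cite{Del}, the cohomology in degrees at most $w$ contributes $\ll q^{jw/2}$ to $E_j(\lambda)$, uniformly in $\lambda$. Let $E_j'$ be the rest of $E_j$. Consider the constant sheaf and the finitely many geometric constituents of the lisse sheaves of Lemma~\ref{lem:lisse}, up to isomorphism. The function $E'_j$ is a linear combination of the trace functions of those that are defined over $\FF_{q^j}$, which we normalize to have weight zero. These trace functions are bounded, and by \cite{Del} their Gram matrix differs from the identity by $\ll q^{-j/2}$. So the supremum of $|E_j'|$ is bounded by a constant times its root mean square. We conclude that
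\begin{equation}\label{eq:largej}
|E_j(\lambda)|\ll q^{jw/2}\qquad\text{for all }\lambda\in G(\FF_{q^j}).
\end{equation}

We now descend to $j=1$ with an effective constant. A subvariety of $\Aff^s$ defined by $r$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+2)^{s+r}$ \cite[Theorem~12]{Katz}. For each of $V$, $V_\lambda$ and $G$ we have $s+r=O(n)$. So for $\lambda\in G(\FF_q)$ the trace formula gives
\[
\#G(\FF_{q^j})\,E_j(\lambda)=\sum_i\pm\alpha_i^j\qquad(j\geq1),
\]
with at most $C^n$ terms. Group the terms according to the value of $\alpha_i^d$. By \eqref{eq:largej} and Vandermonde's determinant, each group with $|\alpha_i|>q^{N+w/2}$ has $\sum\pm\alpha_i=0$. Taking $j=1$, we find
\[
\#G(\FF_q)\,|E_1(\lambda)|\leq C^nq^{N+w/2}.
\]
Divide by $\nu(f)$, which is at least $q^{N+\delta-O(1)}$ by \eqref{eq:nu}. This gives
\[
\Big|\frac{r_f(\lambda)}{\overline r_f}-1\Big|\leq C^nq^{O(1)-(d-1)(e-m)/4}.
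\]
Since $e-m\geq(n-2dm)/d$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:diam}]
For $q\geq q_0(d)$, there is $n_0=(2d+O(1/\log q))m+O(1)$ such that the error in Theorem~\ref{thm:main} is at most $\frac13$ for all $n\geq n_0$. Any vertex is represented by a product $x_0$ of some number $j$ of elements of $S$. Choose $n\equiv j\bmod d$ with $n_0+1\leq n\leq n_0+d+1$. Put $f=(1-t)^n$ and $\lambda=(1-t)^{(n-j)/d}x_0\bmod g$. Then $\det\lambda\equiv f$, so $r_f(\lambda)\geq\frac23\overline r_f>0$. By Lemma~\ref{lem:words}, there is a path of length $n$ from $1$ to the vertex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
The vertex set of $X_d^{q,g}$ contains the image of $\SL_d(\FF_q[t]/g)$, by Theorem~\ref{thm:main}. Hence $\log_{q^{d-1}}|Y_d^{q,g}|=(d+1)m+O(1)$. The lower bound follows from $\diam Y_d^{q,g}\geq\diam X_d^{q,g}$.

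For the upper bound, take two edges with labels $s_0$ and $s_1$. Choose $n$, $f$ and $\lambda$ as in the previous proof, for paths from the end of the first edge to the start of the second. We need a solution $x$ of \eqref{eq:system} such that $s_0x$ and $xs_1$ both have rank $d-1$ modulo $1-t$. Then any two consecutive letters of $s_0xs_1$ have a product of rank $d-1$.

If $xs_1$ has smaller rank, then $x$ kills one of the $(q^{d-1}-1)/(q-1)$ lines in the image of $s_1$ modulo $1-t$. The annihilator of such a line is $Rs$ for one $s\in S$. So $x=x's$, where $x'$ has norm $f'=(1-t)^{n-1}$ and $x'\equiv\lambda s^{-1}$. The same holds on the left for $s_0$. By \eqref{eq:nu} we have $\overline r_{f'}\leq q^{1-d}\,\overline r_f$. The number of unsuitable $x$ is therefore at most
\[
2\cdot\frac{q^{d-1}-1}{q-1}\cdot\frac43\,\overline r_{f'}<\frac{8}{3(q-1)}\,\overline r_f.
\]
For $q\geq5$ this is less than $r_f(\lambda)$. So $\diam Y_d^{q,g}\leq n_0+d+2$.
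\end{proof}

\end{document}
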